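# Flat tori and torsion homology of arithmetic manifolds associated to symplectic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The real cohomology of a compact locally symmetric manifold associated to $\mathrm{Sp}(a,r)$ or $\mathrm{Sp}_{2r}(\mathbb C)$ consists of invariant classes up to about twice the real rank $r$. We show that this vanishing theorem has no analogue with finite coefficients. For every $r\ge 2$ and every prime $p$ there are arithmetic towers in which flat tori span a subspace of $H_r(\,\cdot\,,\mathbb F_p)$ whose dimension is at least a power of the volume. In the compact case these tori are torsion classes. The lower bound also holds for congruence subgroups of $\mathrm{Sp}_{2r}(\mathbb Z[i])$ with $p=2$. We detect the tori by cocycles attached to line bundles of index $r$ on supersingular abelian varieties.

## 1. Introduction

**1.1.** Let $G_\infty$ be either the quaternionic unitary group $\mathrm{Sp}(a,r)$, with $a\ge r\geq 2$, or the complex group $\mathrm{Sp}_{2r}(\mathbb C)$, with $r\ge2$. Set $n=a+r$ in the first case and $n=r$ in the second. The associated symmetric space $D$ has rank $r$.

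Matsushima's formula and the classification of cohomological representations give the following result; see [VZ, §8].

**1.2. Proposition.** *Let $Y=\Gamma\backslash D$ be a compact manifold. Every class in $H^j(Y,\mathbb R)$ is represented by a $G_\infty$-invariant form, provided that $j<2r$ in the first case and $j<2r-1$ in the second.*

In this range the Betti numbers are therefore constant in towers of finite covers. For $\mathrm{Sp}(a,r)$ the range is optimal by work of Li [Li].

It is natural to ask whether homology with finite coefficients also stays bounded in this range, along a tower of principal congruence subgroups of level $\ell^j$. In degree one this follows from the congruence subgroup property. For linear groups, results of this kind hold in the stable range [Cha, CE]. For non-uniform lattices, sublinear growth is known below the rational rank [ABFG]. The large torsion produced by the method of Bergeron and Venkatesh [BV] requires fundamental rank one, which excludes the groups above.

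We show that the answer is negative, already in degree $r$. To our knowledge this is the first lower bound by a power of the volume, for a lattice of higher rank, in a degree where the Vogan–Zuckerman vanishing theorem applies.

**1.3.** We begin with a familiar group. As usual $\Gamma(N)$ denotes the subgroup of elements of $\Gamma$ that are congruent to $1$ modulo $N$.

**1.4. Theorem.** *Let $r\ge2$. There is a congruence subgroup $\Gamma\subset \mathrm{Sp}_{2r}(\mathbb Z[i])$ such that, for all but finitely many primes $\ell$ and all $j\ge1$,*
$$\dim H_r(\Gamma(\ell^{2j}),\mathbb F_2)\ \ge\ \tfrac1{64}\,\ell^{4rj}.$$

**1.5.** The classes we find are geometric. A *compact flat* of $\Gamma\backslash D$ is an immersed $r$-torus $\Delta\backslash \mathbb E$, where $\mathbb E\subset D$ is a maximal flat and $\Delta\subset\Gamma$ acts on $\mathbb E$ as a lattice of translations.

Following Millson and Raghunathan [MR], one usually proves that a totally geodesic cycle is non-zero by intersecting it with another one. Avramidi and Nguyen-Phan [AN] treated flats for $\mathrm{SL}_m(\mathbb Z)$ in this way. That method cannot apply to the flats in the next theorem, since they are torsion classes.

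**1.6. Theorem.** *Let $G_\infty$ be as in §1.1 and let $p^s$ be a prime power. There is a torsion-free cocompact arithmetic lattice $\Gamma\subset G_\infty$ with the following property. For all but finitely many primes $\ell$, the compact flats of $Y=\Gamma(\ell^{2j})\backslash D$ generate a finite subgroup of $H_r(Y,\mathbb Z)$ that contains $(\mathbb Z/p^s)^h$, where*
$$h\ \gg\ \mathrm{vol}(Y)^{\frac1{2n+1}}.$$
*The implied constant is independent of $\ell$ and $j$.*

*Remark.* If $r=2$ then $H_2(Y,\mathbb Q)=0$. Nevertheless every presentation of $\pi_1(Y)$ needs at least $h$ relators.

**1.7. A general theorem.** Fix a prime $p$. Let $B$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$. For a number field $F$ of degree $d$, equip $B_F=B\otimes F$ with its $F$-linear conjugation. We consider a hermitian right $B_F$-module $(V,\mathbf h)$ of rank $n$ of one of two kinds.

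* **(A)** $F$ is totally real. The form $\mathbf h$ has signature $(a,r)$ at one real place and is positive definite at the others.
* **(B)** $F$ is a quadratic extension of a totally real field and has exactly one complex place. Here $V=B_F^r$ and $\mathbf h(x,y)=\sum \bar x_iy_i$.

The group $G=\mathrm U(V,\mathbf h)$ is an $F$-form of $\mathrm{Sp}_{2n}$. Its arithmetic subgroups are lattices in $\mathrm{Sp}(a,r)$ in case (A) and in $\mathrm{Sp}_{2r}(\mathbb C)$ in case (B). They are cocompact as soon as $G$ is compact at some real place. If $F$ is imaginary quadratic and $p$ does not split in $F$, then $B_F\cong M_2(F)$ and $G=\mathrm{Sp}_{2r}$.

We define $\Gamma(N)$ using any integral structure. Two choices agree when $N$ is prime to a suitable integer. Set
$$h(N)=N^{2nd}\prod_{\mathfrak l\mid N}\frac{1-|\mathcal O_F/\mathfrak l|^{-2n}}{2},$$
where $\mathfrak l$ runs over prime ideals of $\mathcal O_F$.

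**1.8. Theorem.** *Let $s\geq1$. Every arithmetic subgroup of $G(F)$ has a torsion-free subgroup $\Gamma$ of finite index with the following property. For all $N$ prime to a fixed integer, the subgroup of*
$$H_r(\Gamma(N^2)\backslash D,\ \mathbb Z/p^s)$$
*generated by compact flats contains $(\mathbb Z/p^s)^{h(N)}$.*

**1.9. Organisation of the paper.** The proof has three steps.

In Section 2 we attach to an elliptic curve $E$ and a quadratic lattice $M$ with $b$ negative squares a line bundle on $E\otimes M$. Its cohomology sits in degree $b$. Restriction to torsion points gives classes of degree $b$ in the cohomology of groups of automorphisms of this bundle. For a general $E$ the automorphism group is orthogonal. For a supersingular $E$ it is a unitary group over $B$.

In Sections 3 and 4 we compute these classes on the Tate curve when $b=1$. They are indefinite theta series. A count of zeros on a modular curve shows that they remain non-zero on an infinitesimal neighbourhood of a supersingular point, whose size does not depend on the level.

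In Section 5 we evaluate the class of degree $r$ on a flat, as a product of $r$ classes of degree one, and we count its conjugates. Theorems 1.4 and 1.6 are deduced in Section 6.

**1.10. More comments.** The series in Section 3 go back to Hecke [He] and are special cases of those of Kudla and Millson [KM]. Polishchuk [Po] related indefinite theta series to Massey products of coherent sheaves. Kings and Sprang [KS] obtained Eisenstein cocycles by restricting equivariant coherent classes on abelian schemes to torsion sections, and Section 2 follows the same principle. The passage from modular forms modulo $p$ to quaternion algebras is in the spirit of Serre's letters [Se]. The use of the deck group to bound a multiplicity from below is as in Sarnak–Xue [SX].

We treat only the commensurability classes of §1.7. We prove no upper bound and make no claim about degrees below $r$. Except in Theorem 1.4, we do not assert that $\Gamma$ is a congruence subgroup.

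# Part 1. Theta classes

## 2. Line bundles of positive index

**2.1. Notations.** A *diagonal lattice* is a free $\mathbb Z$-module $M$ with a symmetric bilinear form $\langle\,,\rangle$ whose matrix in some basis is $S=\mathrm{diag}(m_i)$, with $m_i\in\mathbb Z\setminus\{0\}$. Its *index* $b$ is the number of negative $m_i$.

Let $E$ be an elliptic curve over a noetherian ring $R$ and put $X=E\otimes M$. The principal polarization of $E$ and the matrix $S$ define a homomorphism $\lambda:X\to X^\vee$. Let $\mathcal P$ be the Poincaré bundle and set
$$\mathcal L=(1,\lambda)^*\mathcal P .$$
This line bundle is symmetric and rigidified at the origin. Locally on $\operatorname{Spec}R$ it is the exterior tensor product of the bundles $\mathcal O_E(2m_i[0])$.

By the Künneth formula, $H^j(X,\mathcal L)=0$ for $j\ne b$. The module
$$\mathcal H=H^b(X,\mathcal L)$$
is projective of rank $\prod 2|m_i|$, and its formation commutes with base change.

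Let $U$ be the group of automorphisms $g$ of the abelian scheme $X$ such that $g^\vee\lambda g=\lambda$. It contains $\mathrm O(M)$. For $g\in U$ we have $g^*\mathcal L\cong(1,g^\vee\lambda g)^*\mathcal P=\mathcal L$. Isomorphisms of rigidified line bundles on $X$ are unique, so $\mathcal L$ is canonically $U$-equivariant.

**2.2. The classes $\theta(v,z)$.** Let $\Delta\subset U$ be a subgroup. We use equivariant sheaf cohomology [Gr, Ch. V] and its spectral sequence
$$H^i(\Delta,H^j(X,\mathcal L))\Rightarrow H^{i+j}_\Delta(X,\mathcal L).$$
It has a single non-zero row, so $H^b_\Delta(X,\mathcal L)=\mathcal H^\Delta$.

Suppose that $\Delta$ fixes $v\in\mathcal H$ and $z\in X(R)$. Then $v$ has a unique equivariant lift. Pulling this lift back along $z$ gives a class
$$\theta(v,z)\in H^b(\Delta,z^*\mathcal L).$$
It is linear in $v$. By uniqueness of the lift, it is compatible with base change and with restriction to subgroups.

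Suppose that $M=M'\oplus M''$ is an orthogonal sum and that $\Delta=\Delta'\times\Delta''$ acts factor by factor. The product of the lifts of $v'$ and $v''$ is a lift of $v'\otimes v''$. Hence
$$\theta(v'\otimes v'',(z',z''))=\theta(v',z')\times\theta(v'',z'').\tag{2.2.1}$$

**2.3. Lemma.** *Let $N$ be invertible in $R$, let $z\in X[N](R)$, and let $g=1+NA\in U$ with $A\in\operatorname{End}(X)$. With a suitable sign convention for the Weil pairing $e_N$, the element $g$ acts on $z^*\mathcal L$ by*
$$\psi_z(g)=e_N(Az,\lambda z).$$
*In particular it acts trivially if $g\equiv1 \pmod{N^2}$.*

*Proof.* For $f\in\operatorname{End}(X)$ let $a_f:(f\times1)^*\mathcal P\to(1\times f^\vee)^*\mathcal P$ be the rigidified isomorphism. By uniqueness, and using the biextension structure of $\mathcal P$, we have
$$a_{f+f'}=a_f\otimes a_{f'},\qquad a_{ff'}(x,\xi)=a_{f'}(x,f^\vee\xi)\circ a_f(f'x,\xi),\qquad a_f(x,0)=1.$$
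If $x$ and $\xi$ are $N$-torsion points, then $a_N(x,\xi)$ is an automorphism of a trivialized line, namely the Weil pairing.

The isomorphism $g^*\mathcal L\to\mathcal L$ at $z$ is $a_g(z,\lambda z)$. It is therefore multiplication by
$$a_{NA}(z,\lambda z)=a_A(z,0)\circ a_N(Az,\lambda z)=a_N(Az,\lambda z).\qquad\square$$

**2.4.** Suppose that $b=1$, that $N$ is invertible in $R$ and that $Nz=0$. Let $\gamma\equiv1\pmod{N^2}$ be an element of $U$ that fixes $v$. By Lemma 2.3, the class $\theta(v,z)$ is a homomorphism $\langle\gamma\rangle\to z^*\mathcal L$.

The rigidified isomorphism $\mathcal L^{N^2}\cong[N]^*\mathcal L$ identifies $(z^*\mathcal L)^{\otimes N^2}$ with $R$. We put
$$\Phi(v,z,\gamma)=\theta(v,z)(\gamma)^{\otimes N^2}\in R.$$

# Part 2. Local computations

## 3. The Tate curve

**3.1. Notations.** Let $\Omega$ be a complete, algebraically closed, non-archimedean field of characteristic $p$. Let $E=\mathbb G_m/q^{\mathbb Z}$ be a Tate curve over $\Omega$, and choose compatible rational powers of $q$.

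In this section $M$ has index one. Put $Q(x)=\langle x,x\rangle$ and $(x,y)=2\langle x,y\rangle$. Let $M^*$ be the dual of $M$ with respect to $(\,,)$, so that $|M^*/M|=\dim\mathcal H$. Fix one component $\mathcal C$ of the cone $\{Q<0\}\subset M_{\mathbb R}$. Let $\mathrm O^+(M)$ be the group of isometries of $M$ that preserve $\mathcal C$ and act trivially on $M^*/M$.

Let $T=\mathbb G_m\otimes M$, so that $X^{\rm an}=T/q^M$. The characters of $T$ are the $\zeta^x$, for $x\in M^*$, where $\zeta^x(\alpha\otimes y)=\alpha^{(x,y)}$. Let $\mathcal A$ be the ring of analytic functions on $T$, and write
$$[x]=q^{Q(x)}\zeta^x .$$

The affine group $M\rtimes \mathrm O^+(M)$ acts on formal sums $\sum a_x[x]$ by $g[x]=[gx]$. On $\mathcal A$ this action reads
$$(yf)(\tau)=q^{Q(y)}\zeta^y(\tau)f(q^y\tau),\qquad(\gamma f)(\tau)=f(\gamma^{-1}\tau).\tag{3.1.1}$$

The first formula is a factor of automorphy for $\mathcal L$. By multiplicativity it suffices to check this for $S=(1)$. Invariance then means $f(q\tau)=q^{-1}\tau^{-2}f(\tau)$. This equation is satisfied by
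$$\tau^{-1}(1-\tau)^2\prod_{j\ge1}(1-q^j\tau)^2(1-q^j\tau^{-1})^2,$$
whose divisor on $E$ is $2[0]$. The second formula gives the equivariant structure of §2.1, since it is trivial at the origin.

Rigid GAGA [FvdP] and the vanishing of higher coherent cohomology on $T$ [Ki] now give
$$H^j(X,\mathcal L)=H^j(M,\mathcal A).$$

**3.2. Sums over half-spaces.** Let $J\subset\mathcal C$ be compact. The form $Q$ is positive definite on $c^\perp$, uniformly for $c\in J$. Consequently a series $\sum a_x[x]$ with $|a_x|\le1$ belongs to $\mathcal A$ if its support lies within bounded distance of $\bigcup_{c\in J}c^\perp$.

Consider half-spaces $H=\{x:(x,c)>\alpha\}$ with $c\in\mathcal C$ and $\alpha\in\mathbb R$. The symmetric difference of two of them, with normals $c$ and $c'$, satisfies the preceding condition for the segment $J=[c,c']$.

For $\mu\in M^*/M$ put
$$S_\mu=\sum_{x\in(\mu+M)\cap H}[x].$$
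Modulo $\mathcal A$, this formal sum is independent of $H$ and invariant under $M\rtimes\mathrm O^+(M)$. The cocycle $g\mapsto gS_\mu-S_\mu$ thus defines a class
$$\tilde v_\mu\in H^1(M\rtimes \mathrm O^+(M),\mathcal A)$$
that does not depend on $H$. Let $v_\mu\in H^1(M,\mathcal A)=\mathcal H$ be its restriction.

**3.3. Lemma.** *The $v_\mu$ form a basis of $\mathcal H$. In particular $\mathrm O^+(M)$ acts trivially on $\mathcal H$.*

*Proof.* It suffices to prove linear independence. If $\sum a_\mu v_\mu=0$, there is an $f\in\mathcal A$ such that $\sum a_\mu S_\mu-f$ is $M$-invariant. The coefficient of $[x]$ in this series is then a constant $a'_\mu$ on $\mu+M$. So the coefficient of $[x]$ in $f$ is $a_\mu-a_\mu'$ for $x\in H$ and $-a'_\mu$ for $x\notin H$.

Let $x$ go to infinity in either direction along a line parallel to a negative vector of $M$. Then $|q^{Q(x)}|\to\infty$. The convergence of $f$ forces both constants to vanish, so $a_\mu=0$. $\square$

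For $c\in \mathcal C$ and $\gamma\in\mathrm O^+(M)$ define
$$\kappa_\gamma(w)=\mathbf 1_{(w,\gamma c)>0}-\mathbf 1_{(w,c)>0}\qquad(w\in M_{\mathbb R}).$$
On the support of $\kappa_\gamma$ we have $Q(w)\gg\|w\|^2$.

**3.4. Proposition.** *Let $N$ be prime to $p$ and let $\gamma\in\mathrm O^+(M)$ be congruent to $1$ modulo $N^2$. Let $z\in X[N]$ be the image of $\tau=q^u\eta$, where $u\in N^{-1}M$ and $\eta\in\mu_N\otimes M$. Put*
$$\Theta_\mu=\sum_{w\in\mu+u+M}\kappa_\gamma(w)\,\zeta^{w-u}(\eta)\,q^{Q(w)}.$$
*Then for $v=\sum a_\mu v_\mu$ we have*
$$\Phi(v,z,\gamma)=\pm\Big(\sum a_\mu\Theta_\mu\Big)^{N^2}.$$
*In particular $|\Phi(v,z,\gamma)|\le\max_\mu|a_\mu|^{N^2}$.*

*Proof.* Pull the equivariant lift of $v_\mu$ back to $T$. This gives a class in $H^1(M\rtimes\langle\gamma\rangle,\mathcal A)$ whose restriction to $M$ is $v_\mu$. Since $\mathcal A^M=H^0(X,\mathcal L)=0$, restriction to $M$ is injective. The class is therefore the one defined by $\tilde v_\mu$.

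The affine map $g(x)=\gamma(x+u)-u$ belongs to $M\rtimes\langle\gamma\rangle$. By (3.1.1) it is the lift of $\gamma$ that fixes $\tau$. So, in the trivialization of $\mathcal L$ at $\tau$,
$$\theta(v_\mu,z)(\gamma)=(gS_\mu-S_\mu)(\tau).$$
Take $H=\{(x+u,c)>0\}$, so that $gH=\{(x+u,\gamma c)>0\}$. Since $[x](\tau)=q^{Q(x+u)-Q(u)}\zeta^x(\eta)$, the right-hand side equals $q^{-Q(u)}\Theta_\mu$.

In the analytic trivializations, the isomorphism $\mathcal L^{N^2}\cong[N]^*\mathcal L$ is the identity. By (3.1.1), the fibre at $\tau^N=q^{Nu}$ is identified with the fibre at $1$ through multiplication by $q^{N^2Q(u)}$. This proves the formula. The inequality follows because $|\Theta_\mu|\le1$. $\square$

## 4. A non-vanishing theorem

**4.1. Notations.** Let $L$ be a number field. Let $M\subset\mathcal O_L$ be a subgroup of finite index, with the structure of a diagonal lattice of index one. We call a unit $\epsilon\in\mathcal O_L^\times$ *admissible* if multiplication by $\epsilon$ belongs to $\mathrm O^+(M)$ and has a real eigenvalue $\rho>1$.

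An admissible unit has isotropic eigenvectors $f_\pm\in M_{\mathbb R}$ with eigenvalues $\rho^{\pm1}$. We normalize them so that $c=f_++f_-$ lies in $\mathcal C$, and we use this $c$ to define $\kappa$.

We shall use the following theorem of Chevalley [Che, Théorème 1]. *Let $\mathcal U\subset L^\times$ be a finitely generated subgroup and let $m,N_1\ge1$. There is an integer $N_0$ prime to $N_1$ such that every element of $\mathcal U$ congruent to $1$ modulo $N_0$ lies in $\mathcal U^m$.*

**4.2. Lemma.** *Let $\epsilon$ be admissible. There are a non-zero $x_0\in M$ and coprime integers $N_0,N_1$, with $p\mid N_1$, such that the following holds. Let $N$ be a multiple of $N_0$ prime to $N_1$, and let $\gamma$ be the first positive power of $\epsilon$ that is congruent to $1$ modulo $N^2$. Then the series*
$$\sum_{x\in x_0+NM}\kappa_\gamma(x)\,q^{Q(x)/N^2}$$
*has a coefficient prime to $p$.*

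*Proof.* Choose $x_0$ with $(x_0,f_+)>0>(x_0,f_-)$. Then $(x_0,\epsilon^jc)$ is positive for $j\gg0$ and negative for $j\ll0$. By telescoping,
$$\sum_{j\in\mathbb Z}\kappa_\epsilon(\epsilon^{-j}x_0)=1.\tag{4.2.1}$$

The set
$$\Sigma=\{x\in M:\ Q(x)=Q(x_0),\ \kappa_\epsilon(x)\ne0\}$$
is finite and does not contain $0$. Let $\mathcal U\subset L^\times$ be generated by $\epsilon$, $x_0$ and $\Sigma$. The group $\mathcal U/\langle\epsilon\rangle$ is residually finite. We can therefore choose $m$ such that $x/x_0\notin\langle\epsilon\rangle\,\mathcal U^m$ for every $x\in\Sigma$ outside the $\epsilon$-orbit of $x_0$.

Let $N_1$ be the product of $p$, of $[\mathcal O_L:M]$, and of the absolute norms of $x_0$ and of the elements of $\Sigma$. Let $N_0$ be given by Chevalley's theorem.

Write $\gamma=\epsilon^o$. Then $\kappa_\gamma(x)=\sum_{j=0}^{o-1}\kappa_\epsilon(\epsilon^{-j}x)$. The coefficient of $q^{Q(x_0)/N^2}$ is thus
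$$\sum_{x\in\Sigma}\kappa_\epsilon(x)\cdot\#\{0\le j<o:\ \epsilon^jx\equiv x_0 \bmod NM\}.$$
By the choice of $N_0$, only elements of the orbit of $x_0$ contribute.

Now $M/NM=\mathcal O_L/N$, and $x_0$ is a unit of this ring. For $x$ in the orbit of $x_0$ the cardinality is therefore $o/o'$, where $o'$ is the order of $\epsilon$ modulo $N$. By (4.2.1) the coefficient equals $o/o'$. Since $\epsilon^{o'N}\equiv1\pmod{N^2}$, this integer divides $N$ and is prime to $p$. $\square$

**4.3. From a cusp to a supersingular point.** Put $k=\overline{\mathbb F}_p$. Let $C$ be a connected component of the modular curve over $k$ of full level $3$, or of full level $4$ if $p=3$. Let $\mathcal E\to C$ be the universal elliptic curve; see [KaM].

The curve $C$ is smooth and affine. At each cusp, $\mathcal E$ is a Tate curve over the completed function field. Fix a supersingular point $y_0\in C$, with completed local ring $k[[t]]$.

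The module $\mathcal H$ attached to $\mathcal E\otimes M$ is projective over $k[C]$. It embeds in its base change at a cusp, so $\mathrm O^+(M)$ acts trivially on it by Lemma 3.3.

**4.4. Proposition.** *There is an integer $\nu$, depending on $M$ but not on $\epsilon$ or $N$, with the following property. Let $\epsilon,x_0,N,\gamma$ be as in Lemma 4.2. Then there are a point $P\in\mathcal E(k[[t]])$ of order $N$ and a vector $v\in\mathcal H$ such that*
$$\operatorname{ord}_t\ \theta(v,P\otimes x_0)(\gamma)\le\nu .$$

*Proof.* Fix a finite generating set of the $k[C]$-module $\mathcal H$. For each cusp $y$, let $\Omega_y$ be the completed algebraic closure of the local field at $y$, with the valuation extending $\operatorname{ord}_y$. Choose an integer $\nu_y\ge0$ such that the coordinates of all the generators in the basis $(v_\mu)$ have valuation at least $-\nu_y$. Set $\nu=\sum_y\nu_y$.

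The points of exact order $N$ on $\mathcal E$ form a finite étale cover of $C$. Choose a cusp, and let $C'$ be the component of this cover that contains the point $q^{1/N}$ of the Tate curve at that cusp. Let $e$ be the degree of $C'\to C$, and let $P$ be the tautological point over $C'$.

Apply Proposition 3.4 with $\mu=0$, $u=x_0/N$ and $\eta=1$. The series $\Theta_0$ is the series of Lemma 4.2, so it is non-zero. By linearity, there is a generator $v$ for which
$$\Phi=\Phi(v,P\otimes x_0,\gamma)\in k[C']$$
is non-zero.

Consider a point of the smooth completion of $C'$ that lies above a cusp $y$ with ramification index $e'$. By the inequality in Proposition 3.4, the pole of $\Phi$ at this point has order at most $e'\nu_yN^2$. Hence $\Phi$ has at most $e\nu N^2$ poles, and so at most $e\nu N^2$ zeros, counted with multiplicity.

There are $e$ points of $C'$ above $y_0$. At one of them $\Phi$ vanishes to order at most $\nu N^2$. The completed local ring at that point is $k[[t]]$. Since $\Phi$ is the $N^2$-th power of $\theta(v,P\otimes x_0)(\gamma)$, the proposition follows. $\square$

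# Part 3. Arithmetic manifolds

## 5. Proof of the general theorem

**5.1. Notations.** Let $F,V,G$ be as in §1.7. We regard $V$ as a hermitian space over $B$, with the form $\operatorname{Tr}_{F/\mathbb Q}\mathbf h$. The field $F$ acts on $V$ by self-adjoint endomorphisms, and $G(F)$ is the centralizer of $F$ in the unitary group of this form.

Let $F_0$ be $F$ in case (A), and the totally real subfield of index two in case (B). Let $v_0$ be the place of $F_0$ above which $G$ is non-compact.

**5.2. Lemma.** *There are a quadratic extension $L/F_0$, split at $v_0$ and complex at the other real places, a positive definite quadratic space $W_0$ over $\mathbb Q$, and an isometry*
$$V\cong(L^r\oplus W_0)\otimes_{\mathbb Q}B,$$
*where $L$ carries the form $\operatorname{Tr}_{L/\mathbb Q}(\bar xy)$. They can be chosen so that:*

1. *the elements of $L$ of relative norm one, acting on any one copy of $L$, belong to $G(F)$;*
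2. *if $x=(x_0,\dots,x_0,0)$ with $x_0\in L^\times$, then the map $B_F\to V$, $\xi\mapsto x\xi$, is injective.*

*Proof.* In case (A), take any $L$ with the stated behaviour at infinity. Give $L$ the $F$-bilinear form $\operatorname{Tr}_{L/F}(\bar xy)$, and give $W_0=F^{a-r}$ the standard form. Hermitian forms over $B_F$ are classified by their rank and signatures [Sch, Ch. 10, §1]. Hence $V\cong(L^r\oplus W_0)\otimes_FB_F$. Taking traces gives the isometry and (1). Assertion (2) holds because $B_F$ is a division algebra.

In case (B), write $F=F_0(\delta)$ with $\delta^2\in F_0$. Let $\beta\in B$ be a non-zero pure quaternion and put $\alpha=\beta\otimes\delta\in B_F$. Then $\alpha^2\in F_0$ is positive at $v_0$ and negative at the other real places. It is not a square if $F_0\ne\mathbb Q$. If $F_0=\mathbb Q$, we ensure this by choosing $\beta$ with $\mathbb Q(\beta)\not\cong F$.

Put $L=F_0(\alpha)$ and $W_0=0$. Multiplication identifies $L\otimes_{\mathbb Q} B$ with $B_F$, and conjugation in $B_F$ induces the Galois involution of $L$. The traces $\operatorname{Tr}_{F/F_0}$ and $\operatorname{Tr}_{L/F_0}$ agree on $L$, since both send $1$ to $2$ and $\alpha$ to $0$. This gives the isometry.

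Left multiplication by an element of $L$ of norm one is $B_F$-linear and preserves $\mathbf h$, which proves (1). Finally $x_0$ is invertible in $B_F$, which proves (2). $\square$

The form on $L$ has index one. Choose diagonal lattices $M_1\subset\mathcal O_L$ and $M_0\subset W_0$ of full rank, and put $M=M_1^r\oplus M_0$. This lattice has index $r$. Let $\nu$ be the integer attached to $M_1$ by Proposition 4.4.

**5.3. The group $\Gamma$.** Let $E_0$ be the fibre of $\mathcal E$ at $y_0$. Its endomorphism ring is an order in $B$. Its universal deformation ring is $W(k)[[t]]$, which reduces modulo $p$ to the ring $k[[t]]$ of §4.3. Put
$$W_s=W(k)/p^s,\qquad R=W_s[t]/(t^{r\nu+1}).$$
Let $E$ be the resulting curve over $R$. From now on $X=E\otimes M$, $\mathcal L$ and $\mathcal H$ are taken over $R$.

By Drinfeld's rigidity lemma [Ka, Lemma 1.1.3], the map $\operatorname{End}(E)\to\operatorname{End}(E_0)$ is injective, and its image contains $p^m\operatorname{End}(E_0)$ for some $m$. Hence $\Lambda=\operatorname{End}(X)$ is an order in $\operatorname{End}_B(V)$. The condition $g^\vee\lambda g=\lambda$ reads $\bar g^{\,t}Sg=S$. So the arithmetic group $G(F)\cap\Lambda^\times$ acts on $(X,\mathcal L)$.

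This group is finitely generated, and $R$ is a union of finite rings. It therefore acts on the free $R$-module $\mathcal H$ through a finite quotient. The given arithmetic group thus has a torsion-free subgroup $\Gamma_1\subset\Lambda^\times$ of finite index that acts trivially on $\mathcal H$. We write
$$\Gamma_1[m]=\Gamma_1\cap(1+m\Lambda).$$

By Dirichlet's theorem, the units of $L$ of relative norm one form a group of rank one. A suitable power $\epsilon$ of such a unit of infinite order is admissible for $M_1$. We may also assume that $\epsilon$, acting on any one copy of $L$, lies in $\Gamma_1$.

Let $x_0,N_0,N_1$ be given by Lemma 4.2, and define
$$\Gamma=\Gamma_1[N_0^2].$$
Let $N$ be prime to $N_0N_1$ and put $N'=N_0N$. After excluding finitely many more prime factors of $N$, we have $\Gamma(N^2)=\Gamma_1[N'^2]$.

**5.4. A flat with non-zero period.** Apply Proposition 4.4 to $M_1$ at level $N'$. We obtain $\gamma$, $P$ and $v$. Reduce $P$ and $v$ modulo $t^{r\nu+1}$ and lift them to $R$, taking for $P$ its unique lift of order $N'$.

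By the Künneth formula, $\mathcal H$ is the tensor product of the free modules attached to the summands of $M$. Since $\Gamma_1$ acts trivially on $\mathcal H$, the element $\gamma$ fixes the lift of $v$.

The line bundle on $E\otimes M_0$ is generated by its global sections. Choose a section $\sigma$ whose value at the origin is a unit, and put
$$w=v^{\otimes r}\otimes\sigma\in\mathcal H,\qquad x=(x_0,\dots,x_0,0)\in M,\qquad z=P\otimes x\in X[N'].$$
The group $\Gamma_1[N']$ fixes $w$ and $z$. We thus have a class
$$\theta(w,z)\in H^r(\Gamma_1[N'],z^*\mathcal L).$$

Let $\Delta\cong\mathbb Z^r$ be the subgroup of $\Gamma(N^2)$ generated by the $r$ copies of $\gamma$. Their images in $G_\infty$ have positive real eigenvalues, and they span a lattice in a maximal $\mathbb R$-split torus. So $\Delta$ defines a compact flat.

By (2.2.1), the value of $\theta(w,z)$ on the fundamental class $[\Delta]$ is
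$$\pm\,\theta(v,P\otimes x_0)(\gamma)^{\otimes r}\otimes\sigma(0).$$
Its reduction modulo $p$ has order at most $r\nu$ in $t$, so this reduction is non-zero. Since $R$ is free over $W_s$, the value has additive order exactly $p^s$.

Let $\mathcal T\subset H_r(\Gamma(N^2),\mathbb Z/p^s)$ be the subgroup generated by the $\Gamma$-conjugates of $[\Delta]$. These are classes of compact flats. Put
$$\mathcal T'=p^{s-1}\mathcal T\otimes_{\mathbb F_p}k=p^{s-1}(\mathcal T\otimes_{\mathbb Z/p^s} W_s).$$
To prove Theorem 1.8, it suffices to show that $\dim_k\mathcal T'\ge h(N)$.

By Lemma 2.3, the group $\Gamma(N^2)$ acts trivially on $z^*\mathcal L$. Evaluation of $\theta(w,z)$ therefore gives a $\Gamma(N)$-equivariant map
$$\mathcal T'\to p^{s-1}z^*\mathcal L,$$
and we have just seen that it is non-zero.

The group $\Gamma(N)/\Gamma(N^2)$ is abelian of order prime to $p$. So the character $\psi_z$ of this group occurs in $\mathcal T'$. Since $\mathcal T'$ is a $\Gamma$-module, all the $\Gamma$-conjugates of $\psi_z$ occur as well. Theorem 1.8 now follows from the next lemma.

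**5.5. Lemma.** *If $N$ is prime to a suitable fixed integer, then the character $\psi_z$ of $\Gamma(N)/\Gamma(N^2)$ has at least $h(N)$ conjugates under $\Gamma$.*

*Proof.* For almost all primes $\ell$ we have $\Lambda\otimes\mathbb Z_\ell=\operatorname{End}(T_\ell X)$, and $T_\ell X$ is free of rank $2n$ over $\mathcal O_F\otimes\mathbb Z_\ell$.

Since $F$ is self-adjoint, the Weil pairing attached to $\lambda$ has the form $\operatorname{Tr}_{F/\mathbb Q}\circ\,\omega$, where $\omega$ is $F$-bilinear and alternating. For almost all $\ell$ the form $\omega$ is perfect on $T_\ell X$. Its symplectic group over $F\otimes\mathbb Q_\ell$ is $G(F\otimes\mathbb Q_\ell)$.

By strong approximation [PR, Theorem 7.12], the closure of $\Gamma$ in the finite adelic points of $G$ is open. We may therefore assume that $N$ is odd and unramified in $F$, and that $\Gamma$ is dense in $\prod_{\ell\mid N}\mathrm{Sp}(T_\ell X,\omega)$.

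Put $z_1=N_0z\in X[N]$. We claim that $z_1$ is a unimodular vector of the free $\mathcal O_F/N$-module $X[N]$. The injection of Lemma 5.2(2) has a $B$-linear retraction, and both maps are integral at almost all primes. Tensoring with $E[N]$, we see that
$$\mathcal O_F\otimes E[N]\to X[N],\qquad \alpha\otimes P'\mapsto\alpha(P'\otimes x),$$
is injective when $N$ is prime to a fixed integer. The point $N_0P$ has order $N$. So $z_1$ has zero annihilator in $\mathcal O_F/N$, which proves the claim.

Write an element of $\Gamma(N)$ as $g=1+N_0^2NA$. Lemma 2.3 gives
$$\psi_z(g)=e_{N'}(N_0Az,\lambda z)=e_N(Az_1,\lambda z_1).$$
By density, $A$ modulo $N$ runs over the whole Lie algebra $\mathfrak{sp}(X[N],\omega)$. Take $A=\alpha\,\omega(\cdot,y)\,y$, with $\alpha\in\mathcal O_F/N$ and $y\in X[N]$. We find that $\psi_z$ determines the quadratic form $y\mapsto\omega(z_1,y)^2$.

Suppose that a vector $z_2$ gives the same quadratic form. Polarization gives
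$$\omega(z_1,y)\,\omega(z_1,y')=\omega(z_2,y)\,\omega(z_2,y')\qquad\text{for all } y,y'.$$
Choose $y$ with $\omega(z_1,y)=1$. Then $z_1=\omega(z_2,y)\,z_2$ and $\omega(z_2,y)^2=1$. Thus $\psi_z$ determines $z_1$ up to a sign at each prime $\mathfrak l\mid N$.

Conjugation by $\Gamma$ replaces $z_1$ by its $\Gamma$-translates. By density, these are all the unimodular vectors, and their number is
$$N^{2nd}\prod_{\mathfrak l\mid N}\big(1-|\mathcal O_F/\mathfrak l|^{-2n}\big).$$
Dividing by the number of choices of signs gives $h(N)$. $\square$

# Part 4. Applications

## 6. Growth of torsion

**6.1. Notations.** Let $\Gamma$ be as in Theorem 1.8, and let $N=\ell^j$ with $\ell$ outside a finite set. At most $d$ primes of $F$ divide $N$, so $h(N)\ge4^{-d}N^{2nd}$. Moreover
$$[\Gamma:\Gamma(N^2)]\le|\mathrm{Sp}_{2n}(\mathcal O_F/N^2)|\le N^{2dn(2n+1)}.$$
It follows that
$$h(N)\ge4^{-d}\,[\Gamma:\Gamma(N^2)]^{\frac1{2n+1}}.\tag{6.1.1}$$

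**6.2. Proof of Theorem 1.6.** For $\mathrm{Sp}(a,r)$ use case (A) with $F=\mathbb Q(\sqrt2)$. For $\mathrm{Sp}_{2r}(\mathbb C)$ use case (B) with $F=\mathbb Q(\sqrt[4]2)$. In both cases $G$ is compact at a real place, so the group $\Gamma$ of Theorem 1.8 is cocompact.

Since $r\ge2$, Proposition 1.2 applies in degree $r$. An invariant $r$-form vanishes on every maximal flat, because a reflection of the Weyl group preserves the form and reverses the orientation of the flat. The compact flats are therefore zero in $H_r(Y,\mathbb R)$. They generate a finite subgroup of $H_r(Y,\mathbb Z)$.

By Theorem 1.8, this finite abelian group has $(\mathbb Z/p^s)^{h(N)}$ as a subquotient, and hence as a subgroup. The lower bound follows from (6.1.1). $\square$

**6.3. Proof of Theorem 1.4.** Take $p=2$, $s=1$ and $F=\mathbb Q(i)$ in case (B). The prime $2$ ramifies in $F$, so $G=\mathrm{Sp}_{2r}$. Let $\Gamma'\subset\mathrm{Sp}_{2r}(\mathbb Z[i])$ be the group given by Theorem 1.8, and let $\Gamma$ be its congruence closure.

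By Bass, Milnor and Serre [BMS], the congruence kernel of $\mathrm{Sp}_{2r}(\mathbb Z[i])$ is central of order $4$. Hence $\Gamma'(N^2)$ is normal in $\Gamma(N^2)$, with a quotient of order dividing $4$.

The regular representation of this quotient over $\mathbb F_2$ has a filtration by at most four trivial modules. Shapiro's lemma therefore gives, for $N=\ell^j$,
$$\dim H_r(\Gamma(N^2),\mathbb F_2)\ \ge\ \tfrac14\dim H_r(\Gamma'(N^2),\mathbb F_2)\ \ge\ \tfrac14\,h(N)\ \ge\ \tfrac1{64}\,N^{4r}.\qquad\square$$
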